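\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Dif}{\mathcal{D}}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title[Generic conservative diffeomorphisms of class $C^{1+\alpha}$]{On the Birkhoff averages of generic conservative diffeomorphisms of class $C^{1+\alpha}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d\geq3$ there is $\alpha>0$ such that, on any closed connected manifold of dimension $d$, the $C^{1+\alpha}$-generic volume-preserving diffeomorphism is ergodic, and even weakly mixing. The same holds for symplectomorphisms. Genericity refers to the $C^{1+\alpha}$-closure of the smooth maps, and no hyperbolicity is assumed.

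Thus the Oxtoby--Ulam theorem holds in a class to which Pesin theory applies. For a generic map in this class the volume is the only observable measure, and it is either Bernoulli or has a zero Lyapunov exponent.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a continuous map of a compact metric space. A point $x$ is \emph{irregular} if the Birkhoff averages $\frac1n\sum_{i<n}\varphi(f^i(x))$ diverge for some continuous function $\varphi$. The set $I(f)$ of these points is null for every invariant measure, although it often has full entropy \cite{BS}. Dong, Oprocha and Tian \cite{DOT} proved that it has full entropy whenever $f$ has the shadowing property and positive entropy. Building on \cite{AA}, they also described what is observable for a $C^0$-generic map of a manifold. Lebesgue almost every orbit equidistributes towards an SRB-like measure, while the irregular points carry infinite entropy.

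One would like to have such a description for differentiable maps. The tools of \cite{AA,DOT} are then lost: shredding is not a small perturbation, and shadowing can fail robustly \cite{BDT}. For dissipative diffeomorphisms the irregular set may even have positive volume \cite{KS}. For conservative ones it is null by Birkhoff's theorem, and the problem is to identify the limits of the averages. In other words, is the generic map ergodic?

Oxtoby and Ulam \cite{OU} showed that the answer is positive for homeomorphisms. In high regularity it is negative, by KAM theory (see e.g.\ \cite{Xia}). For the $C^1$ topology a positive answer was conjectured by Katok, see \cite{BFP}. In that topology Bonatti and Crovisier \cite{BC} proved generic transitivity, and Avila, Crovisier and Wilkinson \cite{ACW,ACWs} proved generic ergodicity among maps of positive metric entropy (see also \cite{ABW}). These works use perturbation lemmas based on the scale invariance of the $C^1$ norm, which no H\"older norm of the derivative shares. Above $C^1$, the published results on generic ergodicity known to us assume some form of hyperbolicity, as in \cite{BW,RHRHU}.

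Throughout the paper $M$ is a closed connected smooth manifold of dimension $d$, and $\omega$ is a smooth volume form or symplectic form on $M$. We write $m$ for the induced probability measure and call a map \emph{conservative} if it preserves $\omega$. Let $\Dif^{1+\alpha}(M,\omega)$ be the closure of the set of conservative $C^\infty$ diffeomorphisms in the space of $C^{1+\alpha}$ diffeomorphisms. It is a separable Baire space. Our main result is the following.

\begin{thm}\label{main}
For every $d\geq 3$ there is $\alpha_0=\alpha_0(d)>0$ such that, for $0<\alpha\leq\alpha_0$, the generic $f\in\Dif^{1+\alpha}(M,\omega)$ is weakly mixing with respect to $m$. In particular, it is ergodic.
\end{thm}

\begin{ex}
The map $(x,y)\mapsto(x+y,y)$ of $\mathbb T^2\times\mathbb T^2$ is symplectic and integrable. Most of its invariant tori survive Hamiltonian perturbations which are small in a high regularity. By Theorem~\ref{main}, its generic $C^{1+\alpha}$ perturbation has no invariant set of volume strictly between $0$ and $1$.
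\end{ex}

Since $\alpha>0$, the theorem can be combined with Pesin theory. This gives a differentiable counterpart of the generic theorem of \cite{DOT}; the terms are recalled in Section~\ref{pre}.

\begin{cor}\label{cor}
Let $d\geq3$ and $0<\alpha\leq\alpha_0$. For generic $f\in\Dif^{1+\alpha}(M,\omega)$, the set $\mathcal G$ of points whose orbits equidistribute towards $m$ satisfies:
\begin{enumerate}
\item $m(\mathcal G)=1$, so $m$ is an SRB measure and is the only SRB-like measure;
\item $\htop(f,\mathcal G)$ is the sum of the positive Lyapunov exponents of $m$;
\item either $m$ has a zero Lyapunov exponent, or $(f,m)$ is Bernoulli and $\htop(f,I(f))\geq\htop(f,\mathcal G)>0$.
\end{enumerate}
\end{cor}

To prove Theorem~\ref{main} we compose $f$ with a random diffeomorphism made of independent local pieces. An orbit which never comes close to its own past meets new randomness at each step. It then behaves like a Markov chain, and this chain mixes whatever $f$ is. The difficulty lies in the returns, above all in the early ones. They are controlled by our second result, which has an almost optimal exponent and holds in every dimension.

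\begin{thm}\label{returns}
Let $d\geq2$ and $\delta>0$. There is $\gamma=\gamma(d,\delta)\in(0,\delta)$ with the following property. For every conservative $C^\infty$ diffeomorphism $f$ and all small $\sigma>0$ there is a random conservative $C^\infty$ diffeomorphism $W$ such that:
\begin{enumerate}
\item $W$ is $C\sigma^\gamma$-close to the identity in $C^1$ and has $C^2$ norm at most $C\sigma^{-2}$, where $C$ does not depend on $\sigma$;
\item if $u_0,u_1,\dots$ are $m$-preserving homeomorphisms moving points by at most $\sigma$, the point $x_0$ has law $m$ and is independent of $W$, and $x_{t+1}=u_tWf(x_t)$, then
$$\PP\big(\dist(x_i,x_j)\leq\sigma\text{ for some }0\leq i<j\leq\sigma^{-\gamma}\big)\leq\sigma^{d-\delta}.$$
\end{enumerate}
\end{thm}

A $C^{1+\alpha}$-small perturbation at scale $r$ moves points by much less than $r$, so a power of $r$ is lost whenever one changes scale. The proof of Theorem~\ref{returns} keeps these losses from accumulating. Where $Df^n$ stays moderate, linear algebra shows that only $d+1$ changes of scale are needed. Where it does not, the expansion of $f$ compensates for the loss.

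Several ideas have predecessors. Random perturbations were used to prove generic statements by Bochi \cite{Bo}. Kaloshin and Hunt \cite{KH} estimated the probability of close returns through the arithmetic of return times, at distances superexponentially small in the period. Comparing a motion in a frozen random medium with a Markov process up to its first self-intersection is standard in probability \cite{KP,ES}. Our random partitions are of the type used in \cite{Ba}, and Lemma~\ref{energy} is Nash's argument \cite{Na} (compare \cite{FNW}).

\begin{rem}
The exponent $\alpha_0$ given by the proof is very small. We do not obtain Theorem~\ref{main} for surfaces, since Section~\ref{sec:main} uses the transience of random walks. We prove nothing about dissipative maps.
\end{rem}

\section{Preliminaries}\label{pre}

\subsection{Notions and notations}
Fix a Riemannian metric with volume $m$ and a conservative $C^\infty$ diffeomorphism $f$. All constructions depend on a parameter $\sigma\to0$. Constants $C,c>0$ may depend on everything except $\sigma$. In an \emph{exponent}, $O(1)$ denotes a number bounded in terms of $d$ only. A probability is \emph{negligible} if it is at most $C\sigma^{10d}$. For functions, $\|\cdot\|$ is the $L^2$ norm.

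By the theorems of Moser and Darboux, each $z\in M$ has a chart $\psi_z$ with values in $T_zM$ such that $\psi_z(z)=0$, $D\psi_z(z)=\mathrm{id}$, and $\psi_z$ sends $\omega$ to a constant form. These charts can be taken of uniform size and with uniformly bounded derivatives. Tangent spaces at nearby points are identified by parallel transport. Using a chart instead causes a relative error of the order of the distances involved.

A finite sequence is \emph{$s$-separated} if its terms are at mutual distances greater than $s$. One term is \emph{$s$-isolated} if it is at distance at least $s$ from the others.

\subsection{Invariant measures}
Let $p\omega(x)$ be the set of limit points of $\frac1n\sum_{i<n}\delta_{f^i(x)}$. As in \cite{CE,DOT}, a measure $\mu$ is \emph{SRB} if $p\omega(x)=\{\mu\}$ on a set of positive volume. It is \emph{SRB-like} if each of its neighborhoods meets $p\omega(x)$ for a set of $x$ of positive volume. We write $\htop(f,E)$ for Bowen's entropy of an arbitrary set $E$ \cite{Bow}.

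\subsection{Random layers}
Let $r,\theta,e>0$ be such that $r$, $\theta$ and $e/(\theta^2r)$ are positive powers of $\sigma$. Choose a maximal $r$-separated set of \emph{sites} $z_1,z_2,\dots$ in $M$. To the site $z_i$ attach a radius $\varrho_i$, uniform in $[r,2r]$, and a vector $v_i$, uniform in the ball of radius $e$ in $T_{z_i}M$. All these variables are independent. The \emph{cells}
$$B(z_i,\varrho_i)\setminus\bigcup_{j<i}B(z_j,\varrho_j)$$
partition $M$. A point $x$ is \emph{deep} if $B(x,5\theta r)$ lies in one cell. A given point fails to be deep with probability at most $C\theta$.

By mollification we get functions $\chi_i$, supported in the interior of the $i$-th cell, with $|D^k\chi_i|\leq C_k(\theta r)^{-k}$, and equal to $1$ at the points whose $2\theta r$-ball lies in that cell. In the chart $\psi_{z_i}$ let $\eta_i$ be the standard primitive, with linear coefficients, of the constant form $\iota_{v_i}\omega$. Define a vector field $X$ by $\iota_X\omega=\sum_i\mathrm d(\chi_i\eta_i)$. Its time-one map is an \emph{elementary map}. It is conservative, preserves each cell, and translates the deep points of the $i$-th cell by $v_i$ in the chart $\psi_{z_i}$.

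A \emph{layer of type $(r,\theta,e)$} is a composition $\ell$ of $D$ independent elementary maps. Here $D$ is an even constant, so large that $\theta^D$ is negligible. Layers have the following properties.
\begin{enumerate}[(L1)]
\item $\ell$ moves points by at most $Ce/\theta\ll r$, is $Ce/(\theta^2r)$-close to the identity in $C^1$, and has $C^2$ norm at most $C+Ce/(\theta^3r^2)$.
\item $\ell(x)$ depends only on the variables at sites within $10r$ of $x$. Moreover, $\ell^{-1}$ is a layer of the same type.
\item The law of $\ell(x)$ is the sum of a measure with density at most $Ce^{-d}$ and a measure of negligible mass. It dominates $ce^{-d}m$ on $B(x,e/2)$.
\end{enumerate}
Property (L1) follows from $|D^kX|\leq Cer(\theta r)^{-k-1}$. For (L2), note that inverting an elementary map changes each $v_i$ to $-v_i$. For the first part of (L3), consider the first elementary map whose input is deep. It exists except with probability $(C\theta)^D$, its output is uniform in a ball of a chart, and the later maps are independent and preserve $m$. The lower bound holds for one elementary map and survives composition.

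\subsection{Pseudo-orbits}
A sequence $(x_t)$ is an \emph{$\eta$-pseudo-orbit} of a map $G$ if $\dist(G(x_t),x_{t+1})\leq\eta$ for all $t$. For a pseudo-orbit of $f$ with small errors, let $A_t\colon T_{x_t}M\to T_{x_{t+1}}M$ be $Df(x_t)$ followed by parallel transport. Put $A_{i,j}=A_{j-1}\cdots A_i$. These maps have determinant of modulus $1$.

An interval of times $[a,b]$ is \emph{$\Lambda$-tame} if $\|A_{i,j}^{\pm1}\|\leq\Lambda$ for $a\leq i\leq j\leq b$. Its \emph{complexity} is the least number of consecutive $\Lambda$-tame intervals, sharing endpoints, into which it can be cut. For large $\Lambda$ a single step is tame. Complexity is monotone and subadditive.

\section{Some auxiliary lemmas}

We begin with the observation which allows us to replace a frozen layer by independent copies.

\begin{lem}\label{renew}
Consider a procedure which evaluates a layer $\ell$ of scale $r$ at finitely many points in succession. Each point is a function of the earlier results and of randomness independent of $\ell$. Give the evaluations deterministic labels, and consider also the procedure which uses an independent copy of $\ell$ for each label. Restricted to the event that points with different labels are more than $20r$ apart, the two procedures have the same law, jointly with the outside randomness.
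\end{lem}
\begin{proof}
Reveal the variables at a site when they are first needed. By (L2), on the event in question no site is needed under two labels. So both procedures read the same kind of independent variables in the same order.
\end{proof}

We call this operation \emph{renewal}. The same proof applies to several independent layers at once.

\begin{lem}\label{stab}
Let $\Lambda$ be large, $n\leq\sqrt\Lambda$ and $\beta,\eta\leq\Lambda^{-6}$. Let $G$ be a diffeomorphism $\beta$-close to $f$ in $C^1$. Let $(x_t)_{t=0}^n$ and $(y_t)_{t=0}^n$ be $\eta$-pseudo-orbits of $G$ such that $(x_t)$ is $2\Lambda$-tame and $\dist(x_i,y_i)\leq\eta$ for some $i$. Then $\dist(x_t,y_t)\leq\Lambda^2\eta$ for all $t$. The products of $DG$ along $(y_t)$, and their inverses, differ from the corresponding $A_{s,t}^{\pm1}$ by at most $\Lambda^5(\beta+\eta)$.
\end{lem}
\begin{proof}
The vectors $w_t=\exp_{x_t}^{-1}y_t$ satisfy $w_{t+1}=A_tw_t+O(\eta+\beta|w_t|+|w_t|^2)$. Variation of constants and induction, starting from $i$ in both directions, give $|w_t|\leq Cn\Lambda\eta$. Hence $\|DG(y_t)-A_t\|\leq C(\beta+\Lambda^2\eta)$. The same argument bounds the difference of the products by $Cn\Lambda^2(\beta+\Lambda^2\eta)$.
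\end{proof}

The next lemma says that a tame orbit can substantially improve its closest return at most $d+1$ times.

\begin{lem}\label{records}
There is $\nu=\nu(d)\geq6$ with the following property. Let $\Lambda$ be large, $n\leq\sqrt\Lambda$, and let $G$ be $\Lambda^{-\nu}$-close to $f$ in $C^1$. Let $(x_t)_{t=0}^n$ be a $\Lambda$-tame $\eta$-pseudo-orbit of $G$, and let $0<\Lambda^\nu\eta\leq r\leq\Lambda^{-\nu}$. Put
$$\zeta(t)=\max\{r,\dist(x_t,x_0)\},\qquad \mu(t)=\min\{\Lambda^{-\nu},\zeta(1),\dots,\zeta(t)\}.$$
Let $t_0=0$, and let $t_i$ be the first $t\leq n$ with $\mu(t)\leq\Lambda^{-\nu}\mu(t_{i-1})$, as long as it exists. Then:
\begin{enumerate}
\item $x_{t_i-1}$ is at distance at least $\Lambda^{-2\nu}\mu(t_{i-1})$ from all earlier points;
\item $t_{d+2}$ does not exist.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $t=t_i-1$, so that $\mu(t)>\Lambda^{-\nu}\mu(t_{i-1})\geq r$. Suppose that $x_j$, $j<t$, violates the claim. Lemma~\ref{stab}, applied to $(x_s)_{s\leq j}$ and $(x_{s+t-j})_{s\leq j}$, gives $\dist(x_{t-j},x_0)\leq\Lambda^{2-\nu}\mu(t)$. Then $\zeta(t-j)<\mu(t)$, which is absurd.

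(2) Suppose that $t_{d+2}$ exists. The exponents $O(1)$ below do not depend on $\nu$. The true orbit $z_t=G^t(x_0)$ is $2\Lambda$-tame on $[0,n]$ and stays there within $r/2$ of $x_t$. By Lemma~\ref{stab}, for $t\leq n$ and $s=\dist(y,z_0)\leq\Lambda^{-6}$,
\begin{equation}\label{eq:lin}
\dist(G^t(y),z_t)\leq\Lambda^2s,\qquad\|DG^t(y)-DG^t(z_0)\|\leq2\Lambda^5(\Lambda^{-\nu}+s).
\end{equation}
Let $1\leq a,b\leq n$. Consider the walk from $0$ which goes from $t$ to $t+a$ if $t<b$, and to $t-b$ otherwise. It reaches $\gcd(a,b)$ in at most $a+b$ steps (this is the argument of Fine and Wilf \cite{FW}). Applying \eqref{eq:lin} to each step with $y=z_a$ or $y=z_b$, we get $\zeta(\gcd(a,b))\leq\Lambda^{O(1)}\max\{\zeta(a),\zeta(b)\}$. So $n_i=\gcd(t_i,\dots,t_{d+2})$ satisfies
$$\zeta(t_i)\leq\zeta(n_i)\leq\Lambda^{O(1)}\zeta(t_i),\qquad n_i\mid n_{i+1}.$$
Work in the chart $\psi_{z_0}$ and put $v_i=z_{n_i}-z_0$. Let $\vartheta$ denote any quantity of the form $\Lambda^{O(1)-\nu}$. For $i\leq d+1$ we have $0<|v_i|\leq\vartheta$ and $|v_{i+1}|\leq\vartheta|v_i|$. Define
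$$B_i=\frac{n_i}{n_{i+1}}\sum_{0\leq j<n_{i+1}/n_i}DG^{jn_i}(z_0),\qquad\text{so that }\|B_i\|\leq C\Lambda .$$
By \eqref{eq:lin}, $DG^{jn_i}(z_0)v_i=z_{(j+1)n_i}-z_{jn_i}+O(\vartheta|v_i|)$. The sum telescopes to $v_{i+1}$, hence $|B_iv_i|\leq\vartheta|v_i|$.

Now let $l<i$. Each $t=jn_i$ is a multiple of $n_{l+1}$. So both $z_t-z_0$ and $z_{t+n_l}-z_{n_l}$ have norm at most $\Lambda^{O(1)}|v_{l+1}|\leq\vartheta|v_l|$. Therefore
$$DG^t(z_0)v_l=z_{t+n_l}-z_t+O(\vartheta|v_l|)=v_l+O(\vartheta|v_l|),$$
and $|B_iv_l-v_l|\leq\vartheta|v_l|$.

Take a linear relation $\sum_{l=1}^{d+1}a_lv_l/|v_l|=0$ with $\max|a_l|=1$, and let $S_i$ be its $i$-th partial sum. We have shown that $S_{i-1}=B_iS_i+O(\vartheta)$. Descending from $S_{d+1}=0$, we see that all $S_i$, and thus all $a_i$, are at most $\Lambda^{O(1)-\nu}$. For large $\nu$ this is a contradiction.
\end{proof}

The last two lemmas concern Markov operators. For a ball $B$, let $\Pi_B$ be the orthogonal projection of $L^2(m)$ onto the functions supported in $B$ with zero integral.

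\begin{lem}\label{energy}
Let $P$ be a Markov operator preserving $m$. Suppose that $P(x,\cdot)\geq ce^{-d}m$ on $B(G(x),ce)$ for every $x$, where $G$ preserves $m$. Put $\mathcal E(F)=\|F\|^2-\|PF\|^2$. Then:
\begin{enumerate}
\item $\mathcal E(F)\geq ce^2\|F\|^2$ if $\int F\,dm=0$;
\item $\sum_B\|\Pi_BF\|^2\leq C(r/e)^2\mathcal E(F)$ for any family of balls of radius $r\geq e$ with bounded overlap;
\item $\|P^nF\|^2\leq Cs^{-d}\|F\|_{L^1}^2+\exp(-cne^2/s^2)\|F\|^2$ for $e\leq s\leq1$.
\end{enumerate}
\end{lem}
\begin{proof}
We have
$$\mathcal E(F)=\int\Var_{P(x,\cdot)}(F)\,dm(x)\geq ce^{-d}\iint_{\dist(y,y')\leq ce}|F(y)-F(y')|^2\,dm\,dm .$$
So a smooth average $\tilde F$ of $F$ at scale $ce$ satisfies $\|F-\tilde F\|^2+e^2\|\nabla\tilde F\|^2\leq C\mathcal E(F)$. Items (1) and (2) follow from the Poincar\'e inequality on $M$ and on balls. Nash's inequality $\|\tilde F\|^2\leq Cs^2\|\nabla\tilde F\|^2+Cs^{-d}\|\tilde F\|_{L^1}^2$ gives
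$$\mathcal E(F)\geq c(e/s)^2\big(\|F\|^2-Cs^{-d}\|F\|_{L^1}^2\big).$$
Since $P$ contracts $L^1$, iteration gives (3).
\end{proof}

\begin{lem}\label{gap}
Let $\eps$ be a positive power of $\sigma$, and let $q\geq2$ be fixed. For $1\leq i\leq q$ let $h_i$ be a layer of type $(\rho_i,\eps,e_i)$, where $\rho_i=\eps^{4i}\sigma$ and $e_i=\eps^3\rho_i$. On $L^2(M\times M)$ put
$$Q_iF(x,y)=\EE F(h_ix,h_iy)\quad(i<q),\qquad Q_qF(x,y)=\EE F(h_qx,h_q'y),$$
where $h_q'$ is an independent copy of $h_q$. If $F$ vanishes outside $\{\dist(x,y)\leq\sigma\}$, then $\|Q_1\cdots Q_qF\|^2\leq(1-c\eps^{O(1)})\|F\|^2$.
\end{lem}
\begin{proof}
Put $E=\|F\|^2-\|Q_1\cdots Q_qF\|^2$. Each $Q_i$ is an even power of a self-adjoint contraction, so $\|u-Q_iu\|^2\leq\|u\|^2-\|Q_iu\|^2$. Hence all functions $Q_{i+1}\cdots Q_qF$ are within $C\sqrt E$ of $F$. Since $(\|u\|^2-\|Q_iu\|^2)^{1/2}$ is a seminorm bounded by $\|u\|$, it follows that $\|F\|^2-\|Q_iF\|^2\leq CE$ for every $i$.

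Under $Q_i$ the two points move independently if they are more than $20\rho_i$ apart, and they always do so if $i=q$. By (L3) and the variance formula used above, $\int E_i(x)\,dm(x)\leq CE$, where
$$E_i(x)=e_i^{-d}\iint|F(x,y)-F(x,y')|^2\,dm(y)\,dm(y').$$
The integral is over $\dist(y,y')\leq e_i/4$, with the restriction $\dist(x,y)\geq30\rho_i$ if $i<q$.

Fix $x$. Let $Y_1$, $Y_i$ (for $1<i<q$) and $Y_q$ be the sets of $y$ with $\dist(x,y)$ in $[40\rho_1,2\sigma]$, $[40\rho_i,80\rho_{i-1}]$ and $[0,80\rho_{q-1}]$, respectively. Each $Y_i$ is connected and is covered by $\eps^{-O(1)}$ balls of radius $e_i/20$ centered in it. Comparing averages along chains of intersecting balls, we find a number $a_i$ with
$$\|F(x,\cdot)-a_i\|^2_{L^2(Y_i)}\leq C\eps^{-O(1)}E_i(x).$$
The function $F(x,\cdot)$ vanishes on a definite proportion of $Y_1$, and $Y_{i-1}$ covers a definite proportion of $Y_i$. Induction on $i$ gives $\|F(x,\cdot)\|^2\leq C\eps^{-O(1)}\sum_iE_i(x)$. It remains to integrate over $x$.
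\end{proof}

\section{Proof of Theorem~\ref{returns}}

We first choose large integers $J$ and $p\geq7$, depending on $d$ and $\delta$. Put $K_0=4pd+1$ and $H=2dp\nu+1$. Then we choose a small $\kappa>0$. We write $X\lesssim Y$ if $X\leq C\sigma^{-o(1)}Y$, where the exponent $o(1)$ depends only on $d,J,p,\kappa$ and tends to $0$ with $\kappa$. Define
$$R_k=\sigma^{k/J},\qquad N_k=\sigma^{-\kappa H^{-k}},\qquad\lambda_k=N_k^p,\qquad\Lambda_k=\lambda_k^{2d},\qquad\Gamma=\Lambda_0^{4K_0}.$$
Let $\gamma=\kappa H^{-(J-1)}$. All times in this section are at most $N_*=\sigma^{-\gamma}$. Note that $N_*\leq N_k\leq\Gamma\lesssim1$ for $k<J$.

For $0\leq k<J$, \emph{band $k$} consists of the scales $r=R_k\Lambda_k^{-3K_0}\lambda_k^{-j}$, $j\geq0$, which are at least $R_{k+1}$. For each of them take a layer of type $(r,N_k^{-2},N_k^{-5}r)$, with $D=2\lceil10d/\gamma\rceil$. Enumerate the scales of all bands as $r_1>\dots>r_I$. Let $\ell_i$ be the corresponding independent layers and $e_i$ their translation sizes. Put $r_0=1$. Then $I=O(1/\gamma)$, $r_{i-1}/r_i\leq\Gamma$ and $\sigma\leq r_I\leq\Gamma\sigma$. We set $W=\ell_I\circ\dots\circ\ell_1$. Item (1) of the theorem follows from (L1).

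The sequence $(x_t)$ will be called the \emph{process}. Each $x_t$ has law $m$ and is independent of the layers, so we may shift time. We may also reverse time. By (L2), a step of the reversed process is again a composition, in a fixed order, of a smooth map ($f^{-1}$), of layers of the same types, and of a homeomorphism moving points by at most $\sigma$. For it we use the maps $A_t^{-1}$, so that tameness is unchanged. They differ from $Df^{-1}$ by no more than a constant times the error of the pseudo-orbit, which is all that Lemmas~\ref{stab} and~\ref{records} require. No argument below depends on the order of composition, and all estimates are uniform in $(u_t)$ and in the direction of time.

All partial compositions of layers are uniformly bi-Lipschitz. So there is a constant $C_1\geq1$ with the following property. If two points are at least $C_1r_l$ apart, then the inputs which they produce for $\ell_l$ at any two steps are more than $20r_l$ apart. Moreover, their images under one step are distinct, whichever realizations of $\ell_l$ are used for the two points.

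For $k\geq1$ let $G_k$ be obtained from a step by deleting $u_t$ and the layers of the bands $k,k+1,\dots$. By the choice of $H$,
\begin{equation}\label{eq:Gk}
\begin{gathered}
G_k\text{ is }\Lambda_k^{-\nu}\text{-close to }f\text{ in }C^1,\\
\text{the process is a }CR_k\Lambda_k^{-3K_0}\text{-pseudo-orbit of }G_k.
\end{gathered}
\end{equation}
In Steps 2--4 we fix $1\leq k<J$ and write $N,\lambda,\Lambda$ for $N_k,\lambda_k,\Lambda_k$. Tameness and complexity refer to this $\Lambda$.

\medskip
\textbf{Step 1:} \emph{An isolated point makes a return unlikely.}

Let $i<n$, let $r\geq\sigma$ and $0<s\leq\operatorname{diam}M$, and let $\mathcal A$ be an event determined by $x_0,\dots,x_i$. Then, up to a negligible term,
\begin{equation}\label{eq:kick}
\PP\big(\mathcal A,\ x_i\text{ is $s$-isolated in }(x_t)_{t<n},\ \dist(x_0,x_n)\leq r\big)\leq\Gamma^{3d}(r/s)^d\,\PP(\mathcal A).
\end{equation}
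This is trivial if $s<C_1r_I$. Otherwise take the first $l\geq1$ with $C_1r_l\leq s$, so that $e_l\geq s/\Gamma^2$. Renew $\ell_l$ at step $i$. Given everything else, $x_n$ is then the image of the output of the new copy under an $m$-preserving map. So (L3) gives \eqref{eq:kick}.

\medskip
\textbf{Step 2:} \emph{Tame returns.}

We claim that for $r\geq R_k$ and $n\geq1$,
\begin{equation}\label{eq:tame}
\PP\big([0,n]\text{ is tame},\ \dist(x_0,x_n)\leq r\big)\lesssim r^d.
\end{equation}
We may assume that $\Lambda^\nu R_k\leq r\leq\Lambda^{-\nu}$. By \eqref{eq:Gk}, Lemma~\ref{records} applies. It gives times $t_0<\dots<t_j$ with $j\leq d+1$ and $\mu(t_j)<\Lambda^\nu r$. Fix these times, and fix dyadic numbers $s_i$ with $s_i\leq\mu(t_i)<2s_i$. The number of choices is $\lesssim1$.

For each $i\geq1$, the point $x_{t_i-1}$ is $\Lambda^{-2\nu}s_{i-1}$-isolated from its predecessors, and $\dist(x_0,x_{t_i})\leq2s_i$. We apply \eqref{eq:kick} successively for $i=1,\dots,j$. The probability of all these events is $\lesssim\prod_i(s_i/s_{i-1})^d\lesssim r^d$.

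\medskip
\textbf{Step 3:} \emph{Returns of bounded complexity.}

Let $U(K)\geq1$ be the least number such that, for all $r\geq R_k$ and $1\leq n\leq N_*$,
$$\PP\big([0,n]\text{ has complexity}\leq K,\ \dist(x_0,x_n)\leq r\big)\leq U(K)r^d.$$
We claim that $U(2K)\leq\Gamma^{O(1)}U(K)$. If the complexity of $[0,n]$ lies in $(K,2K]$, there is $0<i<n$ such that $[0,i]$ and $[i,n]$ have complexity at most $K$. Let $x_j$ be the point of $(x_t)_{t\leq n}$ nearest to $x_i$, with $j\neq i$. Fix $i$ and $j$. Reversing time if necessary, we may assume that $j<i$.

The case $\dist(x_i,x_j)\leq r$ has probability at most $U(K)r^d$. For the case $s<\dist(x_i,x_j)\leq2s$, with $s=r,2r,4r,\dots$, apply \eqref{eq:kick} to $\mathcal A=\{[j,i]\text{ has complexity}\leq K,\ \dist(x_i,x_j)\leq2s\}$. The probability is at most $\Gamma^{3d}(r/s)^dU(K)(2s)^d$ plus a negligible term. Summing over $i,j,s$ proves the claim.

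From now on $K=((I+1)D+2)K_0$. Since $K\leq C\kappa^{-2}$ with $C$ independent of $\kappa$, we have $\Gamma^{\log K}\lesssim1$. By \eqref{eq:tame}, $U(2K)\lesssim1$. Let $\mathcal O_k$ be the event that $(x_t)$ fails to be $R_k$-separated on some subinterval of $[0,N_*]$ of complexity at most $2K$. We obtain
\begin{equation}\label{eq:Ok}
\PP(\mathcal O_k)\lesssim R_k^d.
\end{equation}

\medskip
\textbf{Step 4:} \emph{Expansion amplifies the noise.}

Suppose that $r_{l-1},r_l,r_{l+1}$ belong to band $k$. Call an interval \emph{ripe} if its complexity is exactly $K_0$. The \emph{companion} of the process on $[a,b]$ is the sequence $y_a=x_a,y_{a+1},\dots,y_b$ obtained by the same rule as $(x_t)$, except that each step uses a new independent copy of $\ell_l$. Let $\pi_{a,b}$ be the law of $y_b$ given $x_a$ and the layers other than $\ell_l$. Call $[a,b]$ \emph{heavy} if
$$\pi_{a,b}\big(B(x_b,C_1r_l)\big)>\pi_0:=N^{5d+4}\lambda^{-d}.$$
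We prove the following claim.

\emph{The probability that an interval on which $(x_t)$ is $R_k$-separated contains $D$ consecutive ripe heavy intervals is negligible.}

Fix the $D$ intervals; there are at most $N^{2D}$ choices. Take conditionally independent companions on them, and say that a companion \emph{meets} if $\dist(x_b,y_b)<C_1r_l$. By Markov's inequality, it suffices to show that the event
$$\text{``all intervals are ripe, their union is $R_k$-separated, all companions meet''}$$
has probability at most $(CN^{5d+1}\lambda^{-d})^D$. The total probability is then at most $N^{2D}(CN^{-3})^D$, which is negligible.

On this event, \eqref{eq:Gk} and $K_0$ applications of Lemma~\ref{stab} give $\dist(x_t,y_t)\leq C\Lambda^{-K_0}R_k$. So points which belong to different times are at least $R_k/2$ apart. By Lemma~\ref{renew} we may renew all layers of band $k$ at every step. At a given step the process and its companion then share the copies of all these layers except $\ell_l$. We condition on the other bands. By the Markov property, it remains to prove that in this renewed model, for every value of $x_a$,
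\begin{equation}\label{eq:meet}
\PP\big([a,b]\text{ is ripe and the companion meets}\big)\leq CN^{5d+1}\lambda^{-d}.
\end{equation}
We distinguish three cases.

(a) Call a step \emph{shallow} if some elementary map of band $k$ receives, from $x$ or from $y$, an input which is not deep. Given the past, a step is shallow with probability at most $CN^{-2}$. So the probability of at least $pd$ shallow steps is at most $(C/N)^{pd}\leq C\lambda^{-d}$.

(b) Say that a step \emph{splits} if, for some elementary map of band $k$ and of scale at least $r_{l-1}$, the input from $x$ is deep and the input from $y$ lies in another cell. Fix the step and the map, and condition on everything except the vector $v$ of the first of these two cells. Then $y_b$ is determined, whereas $x_b$ has density at most $Ce_{l-1}^{-d}$. So the probability that some step splits and the companion meets is at most $CN(r_l/e_{l-1})^d=CN^{5d+1}\lambda^{-d}$.

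(c) Suppose that $[a,b]$ is ripe, fewer than $pd$ steps are shallow, and no step splits. Call $[i,j]$ \emph{wild} if it is a minimal interval with $\|A_{i,j}\|>\lambda^2$. As $|\det A_{i,j}|=1$ and $\Lambda=\lambda^{2d}$, each interval which is not tame contains a wild one. Two consecutive pieces of an optimal cutting of $[a,b]$ never form a tame interval. So, using only $(x_t)$, we can select $2pd$ wild intervals without common steps. At least $pd$ of them contain no shallow step.

Let $[i,j]$ be one of these. At each of its steps, the layers of band $k$ of scale at least $r_{l-1}$ apply the same translations to both points. In particular, $w_t=\exp_{x_t}^{-1}y_t$ satisfies $|w_t|\leq Cr_{l-1}$ on $[i,j]$. The layers of scale at most $r_{l+1}$ and the maps $u_t$ move points by at most $Cr_{l+1}$. The coarser bands, the nonlinearity of $f$ and the changes of charts contribute at most $C\Lambda^{-1}r_{l-1}\leq Cr_{l+1}$ to $w_{t+1}$. Hence
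$$w_{t+1}=A_tw_t+A_t'(\xi_t'-\xi_t)+O(r_{l+1}),\qquad i\leq t<j.$$
Here $A_t'$ is $\mathrm{id}$ or $A_t$, according to the direction of time. The vectors $\xi_t$ and $\xi_t'$ are the sums of the $D$ vectors $v$ of the cells that $x$ and $y$ visit in their copies of $\ell_l$, transported isometrically to the tangent space at the relevant point of $(x_t)$. Since $r_{l-1}=\lambda^2r_{l+1}$, summation gives
\begin{equation}\label{eq:slab}
\Big|A_{i,j}w_i+\sum_{t=i}^{j-1}A_{t+1,j}A_t'(\xi_t'-\xi_t)\Big|\leq CN\lambda^2r_{l+1}.
\end{equation}

Condition on the whole process $(x_t)$, on all layers it uses, and on the history of the companion up to time $i$. The vectors making up $\xi'_i,\dots,\xi'_{j-1}$ remain independent and uniform in balls of radius $e_l$, wherever the companion goes. The coefficient of $\xi_i'$ in \eqref{eq:slab} has norm at least $c\lambda^2$. So, if $|w_i|\leq Cr_{l-1}$, the conditional probability of \eqref{eq:slab} is at most $CNr_{l+1}/e_l=CN^6/\lambda\leq C/N$. We apply this to $pd$ wild intervals in succession and sum over the boundedly many choices of them. Case (c) has probability at most $C\lambda^{-d}$. This proves \eqref{eq:meet} and the claim.

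\medskip
\textbf{Step 5:} \emph{Induction over the scales.}

Let $\tau_i$ be the first $t$ such that $x_t$ is within $C_1r_i$ of an earlier point, and let $\tau_0=0$. Put
$$Z_i=r_i^{-d}\sup\PP(\tau_i\leq N_*),$$
the supremum being over $(u_t)$ and both directions of time. Trivially $Z_i\leq\sigma^{-d/J}$ if $i=0$ or $r_i$ is in band $0$. Now let $r_i$ be in band $k\geq1$. By \eqref{eq:Ok}, $r_i^{-d}\PP(\mathcal O_k)\lesssim\sigma^{-d/J}$.

Suppose that $\tau_i\leq N_*$. Take a shortest nontrivial interval whose endpoints are within $C_1r_i$ of each other, and shift it to $[0,n]$. This costs a factor $N^2$, and now $\tau_i=n$ in both directions of time. Outside $\mathcal O_k$, the complexity of $[0,n]$ exceeds $2K$. So its maximal initial and final subintervals of complexity $K$ are disjoint. Let $s'$ and $s''$ be the least distances between points of the process on the initial and the final subinterval. Both exceed $R_k$. Reversing time if necessary, we may assume that $s'\leq s''$.

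The final subinterval, without its last step, contains $I+1$ consecutive groups of $D$ consecutive ripe intervals. One of the groups, with union $[a',b']$, has none of $\tau_1,\dots,\tau_I$ in $(a',b']$. Let $l$ be least with $\tau_l>b'$. Then $1\leq l\leq i$ and $\tau_{l-1}\leq a'$. Moreover $C_1r_l<s'\leq s''$, because the initial subinterval ends before $\tau_l$. Consequently
\begin{equation}\label{eq:iso}
\text{each }x_t\text{ with }t\in[a',b']\text{ is $C_1r_l$-isolated in }(x_t)_{t\leq n}.
\end{equation}

\emph{Case 1: $r_{l-1},r_l,r_{l+1}$ are in band $k$.} By Step 4, outside an event of negligible probability the group contains an interval $[a,b]$ which is not heavy. Fix $a$ and $b$. By \eqref{eq:iso} we may renew $\ell_l$ at each of the steps $a,\dots,b$, keeping the original layer at the other steps. Condition on all original layers and on $x_0,\dots,x_a$. Now $x_b$ has law $\pi_{a,b}$. Restricted to the points for which $[a,b]$ is not heavy, this law gives mass at most $\pi_0$ to any set whose points are less than $C_1r_l$ apart. By (L3) and the choice of $C_1$, the corresponding law of $x_{b+1}$ has density at most $C\pi_0e_l^{-d}=CN^{10d+4}r_{l-1}^{-d}$, up to a negligible mass. The remaining steps are fixed $m$-preserving maps. Since $\tau_{l-1}\leq a$, the probability of this case is at most
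$$CN^{O(1)}\,\PP(\tau_{l-1}\leq N_*)\,(r_i/r_{l-1})^d+C\sigma^{9d}.$$
Note that here $N=(r_{l-1}/r_l)^{1/p}$.

\emph{Case 2: otherwise.} By \eqref{eq:iso} and \eqref{eq:kick} at time $a'$, the same bound holds with $\Gamma^{O(1)}$ in place of $N^{O(1)}$.

Altogether,
$$Z_i\leq C\sigma^{-d/J-o(1)}+C\sum_{l=1}^i c_{l,i}Z_{l-1},\qquad c_{l,i}=\begin{cases}(r_{l-1}/r_i)^{O(1)/p}&\text{in Case 1},\\ \Gamma^{O(1)}&\text{in Case 2}.\end{cases}$$
We iterate this inequality. In Case 2, either $r_{l-1}$ lies in an earlier band than $r_i$, or $l=1$, or $r_i$ is the last scale of its band. So this case occurs at most $2J$ times along any decreasing chain of indices. The factors from Case 1 have product at most $\sigma^{-O(1)/p}$. Therefore $Z_I\lesssim\sigma^{-d/J-O(1)/p}$, and
$$\PP(\tau_I\leq N_*)\lesssim\sigma^{d-d/J-O(1)/p}.$$
Choose $J$ and $p$ large and then $\kappa$ small. The probability is then at most $\sigma^{d-\delta}$ for all small $\sigma$, and $\gamma<\delta$. Since $C_1r_I\geq\sigma$, Theorem~\ref{returns} is proved. \qed

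\section{Proof of Theorem~\ref{main}}\label{sec:main}

In this section $d\geq3$. We first prove a finite-time statement.

\begin{thm}\label{finite}
There is $\alpha_0(d)>0$ with the following property. For every conservative $C^\infty$ diffeomorphism $f$ there are random conservative $C^\infty$ diffeomorphisms $g_\sigma$ such that, as $\sigma\to0$:
\begin{enumerate}
\item $g_\sigma\to f$ in $C^{1+\alpha_0}$, uniformly over the realizations;
\item with $T=\lceil\sigma^{-5/2}\rceil$, we have $\int\varphi\cdot\psi\circ g_\sigma^T\,dm\to0$ in probability, for all bounded $\varphi,\psi$ with $\int\psi\,dm=0$.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step 1:} \emph{Construction.}

Take $\gamma$ and $W$ from Theorem~\ref{returns} with $\delta=1/10$. Put $N=\lfloor\sigma^{-\gamma}\rfloor$ and $\eps=\sigma^{\gamma/L}$, where $L=L(d)$ is large. Let $h_1,\dots,h_q$ be layers as in Lemma~\ref{gap}, independent of each other and of $W$, where $q$ is least with $\rho_q\leq\sigma^7$. Define
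$$g=g_\sigma=h_q\circ\dots\circ h_1\circ W\circ f.$$
Each factor other than $f$ is $C\eps$-close to the identity in $C^1$ and has $C^2$ norm at most $C\sigma^{-8}$. By interpolation, (1) holds with $\alpha_0=\gamma/(10L)$.

For $1\leq i\leq q+1$, let $P_i$ be the transition operator of the following Markov chain. The maps $W,h_1,\dots,h_{i-1}$ are frozen, and each step applies $g$ with new independent copies of $h_i,\dots,h_q$. Put $c_i=\langle\varphi,P_i^T\psi\rangle$. These random variables are bounded, and we have to show that $c_{q+1}\to0$ in probability.

Let $i\leq q$. The layers finer than $h_i$ move points by $o(e_i)$. So, by (L3), Lemma~\ref{energy} applies to $P_i$ and to $P_i^*$ with $e=e_i$. Since $Te_1^2\geq\sigma^{-1/2}\eps^{14}\to\infty$, item (1) of that lemma gives $c_1\to0$.

Conditioning on all copies of the layers $h_j$, we can apply Theorem~\ref{returns} to each of these chains started with law $m$. Averaging over the frozen maps as well, we get
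\begin{equation}\label{eq:short}
\PP\big((x_t)_{t\leq N}\text{ is not $\sigma$-separated}\big)\leq\sigma^{29/10}=o\big((TN)^{-1}\big).
\end{equation}

\medskip
\textbf{Step 2:} \emph{For $i<q$, $c_{i+1}-c_i\to0$ in probability.}

Condition on $G=h_{i-1}\circ\dots\circ h_1\circ W\circ f$. The operator $P=P_{i+1}$ is a function of the independent pairs (radius, vector) which define $h_i$. We index these pairs by their sites $z$, counted with multiplicity, and we order them. The expectation of $P$ is $\bar P=P_i$. Let $P_z$ be obtained from $P$ by resampling the pair at $z$, and put $\Delta_z=P-P_z$. Write $P-\bar P=\sum_zD_z$, where the $D_z$ are the martingale differences for the chosen order.

Let $B_z$ and $B_z'$ be the balls of radius $C\rho_i$ around $z$ and $G^{-1}(z)$, and let $\Pi_z=\Pi_{B_z}$, $\Pi_z'=\Pi_{B_z'}$. Each of the two families of balls has bounded overlap. The function $\Delta_zF$ is supported in $B_z'$, has zero integral, and vanishes if $F$ is constant on $B_z$. Thus
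$$\Delta_z=\Pi_z'\Delta_z\Pi_z,\qquad\text{and likewise}\qquad D_z=\Pi_z'D_z\Pi_z.$$
These operators and their adjoints have norm at most $2$ on $L^2$ and on $L^\infty$. Since $\rho_i/e_{i+1}=\eps^{-7}$, Lemma~\ref{energy}(2) and a telescoping sum give
\begin{equation}\label{eq:tel}
\sum_{j\geq0}\sum_z\|\Pi_z'P^{*j}\varphi\|^2+\sum_{j\geq0}\sum_z\|\Pi_z\bar P^j\psi\|^2\leq C\eps^{-14}.
\end{equation}

\emph{The variance.} Resampling the pair at $z$ changes $c_{i+1}$ by
$$\Big|\sum_{j<T}\langle P^{*j}\varphi,\Delta_zP_z^{T-1-j}\psi\rangle\Big|\leq C\rho_i^{d/2}\sum_{j<T}\|\Pi_z'P^{*j}\varphi\|.$$
By the Efron--Stein inequality \cite{EfS} and \eqref{eq:tel}, $\Var(c_{i+1}\mid G)\leq CT\sigma^d\eps^{-14}\to0$.

\emph{The mean.} We have $P^T-\bar P^T=\sum_{t<T}\sum_zP^tD_z\bar P^{T-1-t}$. The operator $D_z$ has mean zero given all variables other than the pair at $z$, so $\EE(P_z^tD_z)=0$. We may therefore replace $P^t$ by $P^t-P_z^t=\sum_{j+n=t-1}P_z^j\Delta_zP^n$ under the expectation. This gives
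\begin{equation}\label{eq:mean}
\EE(c_{i+1}\mid G)-c_i=\sum_{j+n+t=T-2}\ \sum_z\EE\big\langle\Delta_z^*P_z^{*j}\varphi,\ P^nD_z\bar P^t\psi\big\rangle.
\end{equation}
Each scalar product is at most $C\langle1_{B_z},P^n1_{B_z'}\rangle$ in modulus. The sum of these bounds over $z$ is at most $C$ times the probability that the chain $P$ has $\dist(x_0,x_{n+1})\leq C\rho_i$. By \eqref{eq:short}, the total contribution of the terms with $n<N$ tends to $0$ in $L^1$, as a function of $G$.

For $n\geq N$ we use Lemma~\ref{energy}(3) with $s=\min\{1,e_{i+1}n^{2/5}\}$, for $P^{\lfloor n/2\rfloor}$ and for $P^{*\lceil n/2\rceil}$. A function supported in one of our balls has $\|F\|_{L^1}^2\leq C\rho_i^d\|F\|^2$. Since $d\geq3$, we get
$$\|\Pi_zP^n\Pi_z'\|\leq b_n:=C\big(\sigma^d+\eps^{-7d}n^{-6/5}+\exp(-cn^{1/5})\big).$$
Recall that $P_z$ has the same law as $P$. By the Cauchy--Schwarz inequality and \eqref{eq:tel}, the terms of \eqref{eq:mean} with $n\geq N$ contribute at most
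$$C\eps^{-14}\sum_{n=N}^Tb_n\leq C\eps^{-14}\big(T\sigma^d+\eps^{-7d}N^{-1/5}\big).$$
This tends to $0$ if $L$ is large. Step 2 follows, and so $c_q\to0$ in probability.

\medskip
\textbf{Step 3:} \emph{The chain $P_q$ has no returns at scale $\rho_q$.}

Fix any constant $C_2$. We claim that the chain $P_q$, started with law $m$, satisfies
\begin{equation}\label{eq:long}
\PP\big((x_t)_{t\leq N}\text{ is $\sigma$-separated},\ \dist(x_0,x_n)\leq C_2\rho_q\big)\leq C\sigma^7\qquad(n>N).
\end{equation}
Let $(y_t)$ be a second chain with the same frozen maps and the same starting point, using its own copies of $h_q$. Let $\mathcal M$ be the event that both chains are $\sigma$-separated on $[0,N]$ and $\dist(x_N,y_N)\leq C\rho_q$. We estimate $\PP(\mathcal M)$. Fix a small constant $c_0>0$.

Suppose first that $\dist(x_t,y_t)>c_0\sigma$ for some $t<N$. At the first such time the distance is at most $\sigma/2$. So on $\mathcal M$ the point $x_t$ is $c_0\sigma$-isolated among the points of both chains up to time $N$. Renew $h_1$ for this single evaluation. As in \eqref{eq:kick}, the probability of this case is at most $CN(\rho_q/e_1)^d+C\sigma^{9d}\leq C\sigma^{16}$.

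Otherwise, on $\mathcal M$, points belonging to different times $t<N$ are at least $\sigma/2$ apart. So we may renew $h_1,\dots,h_{q-1}$ at each step, the two chains sharing the copies. Given $W$, the pair $(x_t,y_t)$ is now a Markov chain with operator $VQ_1\cdots Q_q$, where $V$ is the unitary operator induced by $Wf\times Wf$. After one step its law has density at most $Ce_q^{-2d}$, up to a negligible mass. By Lemma~\ref{gap}, the probability that the pair remains $\sigma$-close at all times $t<N$ is at most $Ce_q^{-d}(1-c\eps^{O(1)})^{(N-2)/2}$ plus a negligible term. For large $L$ this is negligible. Hence $\PP(\mathcal M)\leq C\sigma^{16}$.

Now condition on $x_0$ and the frozen maps, and consider the law of $x_{N+1}$ restricted to the event that $(x_t)_{t\leq N}$ is $\sigma$-separated. By (L3), up to a negligible mass it has a density $\Phi$ with
$$\EE\|\Phi\|^2\leq Ce_q^{-d}\,\PP(\mathcal M).$$
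Further steps do not increase the $L^2$ norm of the density. By the Cauchy--Schwarz inequality, the left side of \eqref{eq:long} is at most $C(\rho_q/e_q)^{d/2}\sigma^8\leq C\sigma^7$, as claimed.

Since $T^2\sigma^7\to0$, stationarity together with \eqref{eq:short} and \eqref{eq:long} shows that $(x_t)_{t\leq T}$ is $C_2\rho_q$-separated with probability tending to $1$.

\medskip
\textbf{Step 4:} \emph{Freezing the last layer.}

Run two chains $(x_t)$ and $(x_t')$ with operator $P_q$, independently given the frozen maps, each started with law $m$. The probability that $\dist(x_s,x_t')\leq C_2\rho_q$ for some $s,t\leq T$ is at most $CT^2\rho_q^d\to0$. Take $C_2$ large. By Step 3 and Lemma~\ref{renew}, the joint law of the two chains up to time $T$ is within $o(1)$, in total variation, of the law of the $g$-orbits of two independent points. Therefore
$$\EE c_{q+1}^2=\EE\big[\varphi(x_0)\psi(x_T)\varphi(x_0')\psi(x_T')\big]+o(1)=\EE c_q^2+o(1)\longrightarrow0.\qedhere$$
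\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Let $\varphi_1,\varphi_2,\dots$ be continuous functions which are dense in the space $L^2_0$ of real square integrable functions with zero integral. The set
$$\mathcal U_k=\Big\{g:\ \text{for some }T\geq k,\ \Big|\int\varphi_i\cdot\varphi_j\circ g^T\,dm\Big|<\frac1k\ \text{ for all }i,j\leq k\Big\}$$
is open in $\Dif^{1+\alpha}(M,\omega)$. By Theorem~\ref{finite} its closure contains all conservative $C^\infty$ diffeomorphisms, so it is dense. If $g\in\bigcap_k\mathcal U_k$, then some sequence of powers of its Koopman operator tends weakly to $0$ on $L^2_0$. Hence $g$ has no nonconstant eigenfunction, that is, $g$ is weakly mixing.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor}}]
Let $f$ be weakly mixing. Item (1) follows from Birkhoff's theorem.

The set of generic points of an ergodic measure has the entropy of that measure \cite{Bow}. By Pesin's formula \cite{Pe}, $h_m(f)$ is the sum of the positive Lyapunov exponents, counted with multiplicity. This gives (2).

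Finally, suppose that $m$ has no zero exponent. The exponents add up to zero, so $h_m(f)>0$. An ergodic hyperbolic smooth measure of a $C^{1+\alpha}$ diffeomorphism is isomorphic to the product of a Bernoulli shift and a finite rotation \cite{Pe}. By weak mixing the rotation is trivial. By Katok's theorem \cite{Ka} (see \cite{ACWd} for arbitrary dimension), $f$ has horseshoes with entropy arbitrarily close to $h_m(f)$. A horseshoe has the shadowing property, so by the main theorem of \cite{DOT} its irregular points carry its full entropy. This proves (3).
\end{proof}

\end{document}
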